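# The sharp form of Ghys's conjecture, and the discrete degree of symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the members of a family of finite groups are all quotients of finite groups of diffeomorphisms of one compact connected manifold if and only if they are all quotients of one finitely generated virtually nilpotent group. The nilpotency class in Ghys's conjecture is bounded in terms of the dimension, but neither the class nor the derived length has a universal bound. This answers a question of Csikós, Pyber and Szabó in the negative. We also prove that every compact connected topological $n$-manifold has discrete degree of symmetry at most $n$, answering a question of Mundet i Riera.

## 1. Introduction

Which finite groups act effectively on a given compact connected manifold $M$, if we allow passage to subgroups of bounded index? Two basic questions are how far these groups can be from abelian, and how large the abelian ones can be. Daura Serrano [D] studies both for aspherical manifolds, under hypotheses on the fundamental group. We treat them without any hypothesis on the topology of $M$.

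### Previous results

Csikós, Pyber and Szabó proved Ghys's revised conjecture: every finite subgroup of $\operatorname{Homeo}(M)$ has a nilpotent subgroup whose index is bounded in terms of $M$ [CPS, Theorem 1.3]. Their theorem gives no bound on the nilpotency class. They asked whether class two always suffices for smooth actions [CPS, Question 1.5].

Class two does suffice for closed manifolds of dimension at most four [MS], and in the analogous problem for birational automorphism groups in characteristic zero [G]. D. R. Szabó [Sz] showed that all finite groups of class two and bounded rank act on a single manifold, and described this as conjecturally sharp.

The *discrete degree of symmetry* $\operatorname{disc\text{-}sym}(M)$ is the largest $r$ such that $(\mathbb Z/m)^r$ acts continuously and effectively on $M$ for arbitrarily large $m$. Mundet i Riera asked whether it is at most $n=\dim M$, with equality only for the torus [M1, Question 1.1]. The best general bound for closed manifolds was $3n/2$ [M1]. The bound $n$ was known for special classes [M1, M2, M3]. These include closed aspherical manifolds whose fundamental group $\pi$ has finitely generated centre and for which the finite subgroups of $\operatorname{Out}(\pi)$ have bounded order [D].

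### New results

**Theorem 1.** *For a family $\mathcal F$ of finite groups the following are equivalent.*

(a) *There is a compact connected smooth manifold $M$ such that every member of $\mathcal F$ is a quotient of a finite subgroup of $\operatorname{Diff}(M)$.*

(b) *There is an integer $C$ such that every member of $\mathcal F$ has a nilpotent subgroup whose index, class and number of generators are at most $C$.*

(c) *All members of $\mathcal F$ are quotients of one finitely generated virtually nilpotent group.*

(d) *Statement* (a) *holds with $M$ a simply connected product of spheres.*

This combines a construction with an upper bound. Call a sequence of odd integers $n_i\ge3$ *admissible* if $n_i\ge n_1+\dots+n_{i-1}$ for all $i$.

**Theorem 2.** *Let $\Gamma$ be a finitely generated torsion-free nilpotent group of Hirsch length $h\geq1$, and let $n_1,\dots,n_{h+1}$ be admissible. Every finite-index subgroup of $\Gamma$ contains a finite-index subgroup $\Delta\trianglelefteq\Gamma$ such that $\Gamma/\Delta$ acts freely and smoothly on $S^{n_1}\times\dots\times S^{n_{h+1}}$.*

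**Theorem 3.** *For every $n$ there is $c(n)$ with the following property. If $M$ is a compact connected smooth $n$-manifold, then every finite subgroup of $\operatorname{Diff}(M)$ has a nilpotent subgroup, of index bounded in terms of $M$, whose class and number of generators are at most $c(n)$.*

Theorem 2 shows that no group law holds on all manifolds up to bounded index. In particular, there is no universal bound on the derived length.

**Corollary 4.** *For every nontrivial word $w$ in a free group there is a simply connected product of spheres $S$ with the following property. For every $C$, some finite group acts freely and smoothly on $S$ and has no subgroup of index at most $C$ satisfying the law $w=1$. In particular:*

- *$\operatorname{Diff}(S^3\times S^3\times S^7\times S^{13})$ is not Jordan: its finite subgroups do not have abelian subgroups of bounded index.*
- *Question 1.5 of [CPS] has a negative answer for $S^3\times S^3\times S^7\times S^{13}\times S^{27}$.*

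The earlier closed manifolds with non-Jordan diffeomorphism group that I know of all have infinite fundamental group.

The next result shows that quotients cannot be omitted from Theorem 1(a).

**Theorem 5.** *Let $M$ be a compact connected smooth manifold. For all sufficiently large primes $p$, every finite subgroup of $\operatorname{Diff}(M)$ of exponent $p$ is metabelian.*

Thus only finitely many of the unitriangular groups $\mathrm{UT}_5(\mathbb F_p)$ embed in $\operatorname{Diff}(M)$, although all are quotients of $\mathrm{UT}_5(\mathbb Z)$.

**Theorem 6.** *Let $M$ be a compact connected topological manifold of dimension $n\geq 1$. Then $\operatorname{disc\text{-}sym}(M)\le n$. If equality holds, then $M$ is closed, it has the integral cohomology ring of $T^n$, and its universal abelian cover is acyclic. If in addition $\pi_1M$ is residually finite, then $M$ is homeomorphic to $T^n$.*

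I do not know whether Theorem 3 holds for all continuous actions, or whether residual finiteness can be removed from Theorem 6.

## 2. Actions on products of spheres

A nilmanifold is an iterated circle bundle. We replace each circle by a lens space of large dimension. The classifying space for fibrations with this fibre has finite homotopy groups in a long range, and this lets the fibration descend to a finite quotient group.

Let $\Lambda$ be a finitely generated torsion-free nilpotent group. It is *good* in Serre's sense [Se, I.2.6, Exercises]. In particular, for every finite abelian group $A$, inflation gives
$$\varinjlim_N H^j(\Lambda/N;A)\cong H^j(\Lambda;A),\tag{1}$$
where $N$ runs over the normal subgroups of finite index. The following consequence is standard in profinite homotopy theory.

**Lemma 2.1.** *Let $W$ be a simply connected space with finitely many nonzero homotopy groups, all finite. Every map $f:B\Lambda\to W$ factors up to homotopy through some $B(\Lambda/N)$.*

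*Proof.* Induct on the Postnikov tower. Let $W\to W'$ be its last stage, a principal $K(A,j)$-fibration. By induction, the map $B\Lambda\to W'$ factors through some $g':B(\Lambda/N)\to W'$.

The pullback of the $k$-invariant by $g'$ vanishes on $B\Lambda$. By (1) it vanishes after shrinking $N$, so $g'$ lifts to a map $g$ into $W$. Over $B\Lambda$, the lifts $f$ and $g$ differ by a class in $H^j(\Lambda;A)$. After shrinking $N$ again, this class is inflated from $\Lambda/N$, and we modify $g$ by it. ∎

Let $n\ge3$ be odd and $q\ge1$. Let $L=S^n/(\mathbb Z/q)$ be the standard lens space, and let $\mathcal G$ be the identity component of the monoid of self-maps of $L$.

**Lemma 2.2.** *The group $\pi_i\mathcal G$ is finite for $1\le i<n$.*

*Proof.* The space $L$ is simple, because the deck transformations of $S^n$ are homotopic to the identity. By Federer's spectral sequence [F], $\pi_i\mathcal G$ has a finite filtration whose factors are subquotients of the groups $H^j(L;\pi_{i+j}L)$. Since $n$ is odd, $\pi_{i+j}L$ is finite unless $i+j=n$. In that case $0<j<n$, and $H^j(L;\mathbb Z)$ is finite. ∎

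The simply connected space $B\mathcal G$ carries a universal fibration with fibre $L$ [Ma]. Let $W$ be its $n$-th Postnikov section. By Lemma 2.2, Lemma 2.1 applies to $W$. By obstruction theory,
$$[K,B\mathcal G]\longrightarrow[K,W]\ \text{ is bijective if }\dim K\le n.\tag{2}$$

Let $\kappa\in H^2(B\mathcal G;\mathbb Z/q)=H^2(W;\mathbb Z/q)$ classify the fibrewise first Postnikov section of the universal fibration, which has fibre $K(\mathbb Z/q,1)$. Suppose $K$ is connected, $\pi_2K=0$, and $E\to K$ is classified by $f:K\to B\mathcal G$. Then $\pi_1E$ is the central extension of $\pi_1K$ by $\mathbb Z/q$ with class
$$f^*\kappa\in H^2(K;\mathbb Z/q)=H^2(\pi_1K;\mathbb Z/q).\tag{3}$$

**Proposition 2.3.** *Let $\Gamma$ be finitely generated, torsion-free and nilpotent of Hirsch length $h\geq0$, and let $n_1,\dots,n_h$ be admissible. Every finite-index subgroup $\Gamma_1$ contains a finite-index subgroup $\Delta\trianglelefteq\Gamma$ such that $\Gamma/\Delta$ is the fundamental group of a finite complex of dimension at most $\sum n_i$ whose universal cover is homotopy equivalent to $\prod S^{n_i}$.*

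*Proof.* For $h=0$ take a point. For $h>0$, choose a central subgroup $Z\cong\mathbb Z$ such that $\Lambda=\Gamma/Z$ is torsion-free. We may assume that $\Gamma_1$ is normal. Define $q$ by $\Gamma_1\cap Z=qZ$, and form $L$, $\mathcal G$ and $W$ with $n=n_h$.

Regard $B\Gamma\to B\Lambda$ as a principal circle bundle. The circle $S^1/(\mathbb Z/q)$ acts on $L$, and an orbit generates $\pi_1L$. The associated $L$-bundle therefore has fundamental group $\Gamma/qZ$. Let $f:B\Lambda\to B\mathcal G$ classify this bundle.

For a finite-index subgroup $N\trianglelefteq\Lambda$ contained in the image of $\Gamma_1$, let $\Delta_N$ be its preimage in $\Gamma_1$. Then $\Gamma/\Delta_N$ is a central extension of $\Lambda/N$ by $\mathbb Z/q$. The classes $e_N$ of these extensions are compatible under inflation, and by (3) they inflate to $f^*\kappa$.

By Lemma 2.1 and (1), we can choose $N$ so that $B\Lambda\to W$ factors through a map
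$$g:B(\Lambda/N)\to W\qquad\text{with }g^*\kappa=e_N.$$
This persists when $N$ shrinks. By induction we may therefore also assume that $\Lambda/N=\pi_1K$, where $K$ is a finite complex with
$$\dim K\le n_1+\dots+n_{h-1}\le n,\qquad \widetilde K\simeq\prod_{i<h}S^{n_i}.$$

By (2), the composite $K\to B(\Lambda/N)\to W$ lifts to $B\mathcal G$. Let $E\to K$ be the resulting fibration. Since $\pi_2K=0$, formula (3) gives $\pi_1E\cong\Gamma/\Delta_N$.

The map $\widetilde K\to W$ is null-homotopic, since it factors through $B(\Lambda/N)$. By (2), the fibration is trivial over $\widetilde K$. Hence the universal cover of $E$ is homotopy equivalent to $\widetilde K\times S^n$.

Finally, up to homotopy $E$ is built by attaching one copy of $D^j\times L$ along $S^{j-1}\times L$ for each $j$-cell of $K$. It therefore has the homotopy type of a finite complex of dimension at most $\dim K+n$. ∎

*Proof of Theorem 2.* We use the standard thickening argument. Put $X=\prod_{i\le h}S^{n_i}$, $d=\dim X$ and $k=n_{h+1}\ge d$. Take the complex in Proposition 2.3 to be simplicial, and embed it in $\mathbb R^{d+k+1}$. Let $Q$ be the universal cover of a smooth regular neighbourhood.

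Then $Q$ is compact, parallelizable and homotopy equivalent to $X$, and $\Gamma/\Delta$ acts freely and smoothly on it. Its boundary is simply connected, since the spine has codimension at least three.

By general position, a homotopy equivalence $X\to Q$ is homotopic to an embedding in the interior. The normal bundle is stably trivial and has rank $k+1>d$, so it is trivial. Remove an open tubular neighbourhood. What remains is simply connected by general position. By excision and duality it is an $h$-cobordism from $X\times S^k$ to $\partial Q$, and its dimension is at least seven. By the $h$-cobordism theorem, $\partial Q$ is diffeomorphic to $X\times S^k$. ∎

## 3. Bounding the nilpotency class

In [CPS], an automorphism of order prime to $p$ is controlled by tracking its eigenvalues through a spectral sequence. We use a $p$-adic version of this idea for automorphisms of $p$-power order. We write abelian groups additively, and $A[m]$ denotes the $m$-torsion of $A$.

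**Proposition 3.1.** *For $r,d\geq1$ there are integers $D,N$ with the following property. Let $X$ be a connected $d$-manifold with finitely generated integral cohomology. Let a finite $p$-group $G$ act freely on $X$ and trivially on $H^*(X;\mathbb Z)$. Let $A\trianglelefteq G$ be abelian and generated by $r$ elements. If $p\le D$, assume that $G$ centralizes $A[p^2]$. Then $I^NA=0$, where $I$ is the augmentation ideal of $\mathbb ZG$ and $G$ acts on $A$ by conjugation.*

*Proof.* Put $D=\binom{d+r}{r}$, $B=(2d)^{2D}$ and $E=BD^2$.

*Step 1: reduction.* Let $p^{e_1}>\dots>p^{e_t}$ be the distinct orders of the cyclic factors of $A$, and put $e_{t+1}=0$. Multiplication by $p^{e_{j+1}}$ is a $G$-isomorphism
$$A[p^{e_j}]/A[p^{e_{j+1}}]\cong p^{e_{j+1}}A[p^{e_j}].$$
The right side is a $G$-invariant subgroup of $A$ whose cyclic factors all have the same order. Since $t\le r$, at the cost of multiplying $N$ by $r$ we may assume that $A\cong(\mathbb Z/p^e)^\rho$ with $\rho\le r$.

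*Step 2: one polynomial controls all degrees.* Fix $g\in G$ and write $H^i=H^i(A;\mathbb Z)$. The tensor product of the periodic resolutions shows that $\bigoplus_{i\le d}H^i$ is generated by $D$ elements. By Cayley–Hamilton, it is killed by $f(g)$ for some monic $f\in\mathbb Z[T]$ of degree $D$. We claim that
$$f(g)^{(2d)^i}H^i=0\quad\text{for all }i.\tag{4}$$

The element $g$ acts on the spectral sequence
$$H^a(A;H^j(X;\mathbb Z))\Rightarrow H^{a+j}(X/A;\mathbb Z),$$
and it acts trivially on the coefficients. For $i>d$ we have $H^i(X/A;\mathbb Z)=0$. So $H^i$ has a $g$-invariant filtration whose factors are subquotients of
$$H^{i-j-1}(A;H^j(X;\mathbb Z)),\qquad 1\le j\le d.$$
Decompose $H^j(X;\mathbb Z)$ into cyclic groups and use the exact sequences
$$0\to H^a/mH^a\to H^a(A;\mathbb Z/m)\to H^{a+1}[m]\to0.$$
Only groups $H^a$ with $a<i$ occur. If $f(g)^b$ kills all of them, then $f(g)^{2db}$ kills $H^i$. This proves (4) by induction.

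*Step 3: the eigenvalues are close to 1.* Let $V=H^2=\operatorname{Hom}(A,\mathbb Q/\mathbb Z)\cong(\mathbb Z/p^e)^\rho$. Lift the action of $g$ on $V$ to a matrix $u$ over $\mathbb Z_p$. If $p\le D$, our hypothesis lets us choose $u\equiv1\pmod{p^2}$.

Let $\lambda\in\overline{\mathbb Q}_p$ be an eigenvalue of $u$, and normalize the valuation by $v(p)=1$. Since $g$ is unipotent modulo $p$, we have $v(\lambda-1)>0$.

By the Künneth formula, the cup product embeds $\operatorname{Sym}^mV$ in $H^{2m}$. So (4) gives $f(\operatorname{Sym}^m u)^B\equiv0\pmod{p^e}$ for $0\le m\le D$. Hence
$$v(f(\lambda^m))\ge e/B.$$
For each such $m$, some root $\mu$ of $f$ therefore satisfies $v(\lambda^m-\mu)\ge e/(BD)$. Two of these $D+1$ exponents share a root. Thus $v(\lambda^j-1)\ge e/(BD)$ for some $1\le j\le D$.

If $p>D$, then $v(\lambda^j-1)=v(\lambda-1)$. If $p\le D$, then $v(\lambda-1)\ge2$, and so
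$$v(\lambda^j-1)=v(\lambda-1)+v(j)\le D\,v(\lambda-1).$$
In both cases $v(\lambda-1)\ge e/E$. Put $s=\lceil e/E\rceil$. Summing over the eigenvalues, we obtain
$$\operatorname{tr}(g-1\mid V)\equiv0\pmod{p^s}\quad\text{for all }g\in G.\tag{5}$$

*Step 4: nilpotence.* Let $J$ be the image of $I$ in $R=\operatorname{End}(V)$. It is closed under multiplication, and by (5) all its elements have trace zero modulo $p^s$. Newton's identities and Cayley–Hamilton give $r!\,x^r\in p^sR$ for all $x\in J$.

The Nagata–Higman theorem [H] says that, for associative $\mathbb Q$-algebras without unit, the identity $x^r=0$ implies $x_1\cdots x_\nu=0$, where $\nu=2^r-1$. Clear denominators in the free algebra. This gives an integer $\ell=\ell(r)>0$ such that $r!\,x^r=0$ implies $\ell x_1\cdots x_\nu=0$ in every associative ring. Hence $\ell J^\nu\subset p^sR$.

A $p$-subgroup of $\mathrm{GL}_\rho(\mathbb F_p)$ is conjugate to a unitriangular group, so $J^r\subset pR$. Therefore $J^{r\ell}\subset\ell R$, and $J^{\nu+r\ell}\subset p^sR$. Since $sE\ge e$, we get $J^{(\nu+r\ell)E}=0$. By duality, the same power of $I$ kills $A$. ∎

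*Proof of Theorem 3.* Let $X$ be a component of the bundle of all tangent frames over the interior of $M$. It has dimension $d=n^2+n$ and finitely generated cohomology. A finite subgroup $G\le\operatorname{Diff}(M)$ acts freely on frames, because it preserves a Riemannian metric and $M$ is connected.

By Minkowski's bound on finite subgroups of $\mathrm{GL}_b(\mathbb Z)$ and by [CPS, Theorem 1.3], we may pass to a subgroup of bounded index and assume the following. The group $G$ is nilpotent, preserves $X$, and acts trivially on $H^*(X;\mathbb Z)$ and on every $H^*(X;\mathbb F_p)$. The last condition is an extra restriction only at the finitely many torsion primes of $X$.

Let $P$ be a Sylow $p$-subgroup of $G$, and let $A$ be a maximal abelian normal subgroup of $P$. Then $C_P(A)=A$. The Carlsson–Baumgartner theorem [AP, Theorem 1.4.14] says that if $(\mathbb Z/p)^m$ acts freely on $X$ and trivially on $H^*(X;\mathbb F_p)$, then $m$ is at most the number of degrees in which this cohomology is nonzero. So $A$ is generated by $r=d+1$ elements.

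Take $D,N$ from Proposition 3.1. Put $P_1=P$ if $p>D$, and $P_1=C_P(A[p^2])$ otherwise. In the second case $[P:P_1]\le p^{2r^2}$. The image $\mathfrak a\subset\operatorname{End}(A)$ of the augmentation ideal of $P_1$ satisfies $\mathfrak a^N=0$.

Define $P_i=\{g\in P_1:g-1\in\mathfrak a^i\}$. Then
$$P_1\ge P_2\ge\dots\ge P_N=A\ge\mathfrak aA\ge\dots\ge\mathfrak a^NA=0$$
is a central series. The map $g\mapsto g-1$ embeds $P_i/P_{i+1}$ in $\mathfrak a^i/\mathfrak a^{i+1}$. So every factor is a subquotient of $\operatorname{End}(A)$ or of $A$, and is generated by $r^2$ elements.

Thus $P_1$ has class at most $2N$ and is generated by $2Nr^2$ elements. The same bounds hold for the direct product of the groups $P_1$ over all primes. Its index in $G$ is at most $\prod_{p\le D}p^{2r^2}$. ∎

## 4. Proofs of Theorem 1 and Corollary 4

We write $\gamma_i$ for the terms of the lower central series.

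*Proof of Theorem 1.* Theorem 3 gives (a)⇒(b), and (d)⇒(a) is clear.

Assume (b). Each $G\in\mathcal F$ is generated by $2C$ elements and has a normal subgroup of index at most $C!$ and class at most $C$. Let $F$ be free of rank $2C$, and let $R$ be the intersection of its finitely many normal subgroups of index at most $C!$. Then $F/\gamma_{C+1}(R)$ is virtually nilpotent and maps onto every $G\in\mathcal F$. This proves (c).

Assume (c), with group $\Gamma$. We may take $\Gamma$ infinite. It has a torsion-free nilpotent normal subgroup $\Gamma_0$ of finite index $m$. Let $S$ be a product of spheres provided by Theorem 2 for $\Gamma_0$.

Given a finite quotient $\Gamma/K$, choose a finite-index subgroup $\Delta\le K\cap\Gamma_0$ such that $\Gamma_0/\Delta$ acts freely on $S$. Then $\Gamma$ acts smoothly on $\operatorname{Map}_{\Gamma_0}(\Gamma,S)\cong S^m$. The kernel of this action is the intersection of the conjugates of $\Delta$, which has finite index and lies in $K$. This proves (d). ∎

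*Proof of Corollary 4.* Let $w$ lie in the free group $F$ on $x_1,\dots,x_k$. Choose $c$ such that $w\ne1$ in $\Gamma=F/\gamma_{c+1}(F)$. For $m\geq 1$, the endomorphism $x_i\mapsto x_i^m$ of $\Gamma$ is injective, because it multiplies the free abelian group $\gamma_j/\gamma_{j+1}$ by $m^j$.

So $w(x_1^{C!},\dots,x_k^{C!})\ne1$ in $\Gamma$. By residual finiteness and Theorem 2, this element survives in a finite quotient acting freely on a product of spheres that does not depend on $C$. Every subgroup of index at most $C$ in that quotient contains all $C!$-th powers, so it violates the law.

For the two examples, use $\Gamma=\mathbb Z^c\rtimes\langle y\rangle$ with $c=2,3$, where $y$ acts by a unipotent Jordan block. Its Hirsch length is $c+1$. If $x$ generates $\mathbb Z^c$ as a module, then the $c$-term commutator $[x^m,y^m,\dots,y^m]$ is nontrivial for every $m\ge1$. The same argument applies, with the admissible sequence $3,3,7,13,27$. ∎

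## 5. Groups of prime exponent

In this section $G$ is a finite group of odd prime exponent $p$. Cohomology has coefficients in $\mathbb F_p$ unless stated otherwise.

Let $X$ be a $G$-space with $V=H^*(X)$ finite-dimensional. For a connected complex $Y$ with a map to $BG$, let $X_Y\to Y$ be the pullback of the Borel fibration. We say that $X$ *splits over* $Y$ if $H^*(X_Y)\to V$ is onto.

We recall the Hirsch–Brown model [B, K]. If $\pi_1Y$ acts trivially on $V$, the cochains of $X_Y$ are modelled by $(C^*(Y)\otimes V,d+\alpha)$, where
$$\alpha=\alpha_2+\alpha_3+\cdots,\qquad\alpha_j\in C^j(Y;\operatorname{End}^{1-j}V),\qquad d\alpha+\alpha^2=0.$$
The element $\alpha$ is natural under pullback. The fibration, together with the identification of its fibre cohomology with $V$, determines $\alpha$ up to *gauge equivalence*:
$$\alpha-\alpha'=d\eta+\alpha'\eta-\eta\alpha,\qquad \eta=\eta_1+\eta_2+\cdots,\quad\eta_j\in C^j(Y;\operatorname{End}^{-j}V).\tag{6}$$
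The space $X$ splits over $Y$ exactly when $\alpha$ is gauge equivalent to zero. If $\alpha_i=0$ for $i<j$, then $\alpha_j$ is a cocycle representing the differential $d_j$ of the Serre spectral sequence. If its class vanishes, a suitable $\eta_{j-1}$ removes it.

For $1\ne g\in G$, let $S_g=S^1$ and $P_g=S^1\cup_pe^2$ be the 1-skeleton and 2-skeleton of $B\langle g\rangle$. For commuting elements, products of these spaces map to $BG$ by multiplication.

**Lemma 5.1.** *Suppose $yxy^{-1}=xz$, where $z\ne1$ is central. If $X$ splits over $P_g\times S_z$ for both $g=x$ and $g=y$, then it splits over $P_g\times P_z$ for both.*

*Proof.* By symmetry it suffices to treat $g=x$. The hypothesis implies that $x,y,z$ act trivially on $V$. Consider $\alpha$ over $BA$, where $A=\langle x,z\rangle\cong(\mathbb Z/p)^2$. Write
$$H^*(A)=\Lambda(u,v)\otimes\mathbb F_p[w,t],$$
where $u,v$ are dual to $x,z$ and $w,t$ are their Bocksteins.

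The space $X$ splits over $P_x\times S_z$. By conjugation it also splits over $P_{xz}$. These two spaces together detect $H^2(A)=\langle uv,w,t\rangle$, so we may take $\alpha_2=0$. Then $\alpha_3$ and $\alpha_4$ are cocycles. Write
$$[\alpha_3]=a_0uw+a_1ut+a_2vt,\qquad[\alpha_4]=b_0w^2+b_1wt+b_2t^2+uv(b_3w+b_4t),$$
with coefficients in $\operatorname{End}V$. There is no $vw$ term because $X$ splits over $P_x\times S_z$.

Let $i_j:\mathbb Z/p\to A$ send $1$ to $xz^j$. The homeomorphism $y^j$ intertwines the actions through $i_0$ and $i_j$, and it induces the identity on $V$. So $i_j^*\alpha$ is gauge equivalent to $i_0^*\alpha$.

By (6), the cochain $\eta_1$ of this equivalence is a cocycle, and the degree-three classes agree. The degree-four classes differ by products of classes of degrees one and three. Such products vanish in $H^*(\mathbb Z/p)$. Thus $i_j^*[\alpha_3]$ and $i_j^*[\alpha_4]$ are independent of $j$.

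The map $i_j^*$ substitutes $v=ju$ and $t=jw$. Hence
$$a_1j+a_2j^2=0,\qquad b_1j+b_2j^2=0\qquad\text{for all }j\in\mathbb F_p.$$
So $a_1=b_1=0$, and $[\alpha_3]$ and $[\alpha_4]$ vanish on $P_x\times P_z$. Over this space we first remove $\alpha_3$ using $\eta_2$, which leaves $\alpha_4$ unchanged, and then remove $\alpha_4$. All further obstructions vanish because the space has dimension four. ∎

*Proof of Theorem 5.* Let $X$ be the frame manifold from Section 3, with dimension $d$ and total Betti number $b$. Take $p>\max(2b+1,d+1)$ such that $H^*(X;\mathbb Z)$ has no $p$-torsion. A finite subgroup $G\le\operatorname{Diff}(M)$ of exponent $p$ acts freely on $X$.

Suppose $G$ is not metabelian. Choose $i,j\ge2$ with $[\gamma_iG,\gamma_jG]\ne1$ and $i+j$ maximal. By the three subgroups lemma, this commutator subgroup is central. So there are $x,y\in[G,G]$ with $yxy^{-1}=xz$, where $z\ne1$ is central. Put $Z=\langle z\rangle$.

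If a finite connected complex $S$ maps to $BZ$, then $X_S$ is again a $G$-space, because $Z$ is central. Moreover $(X_S)_Y=X_{Y\times S}$. The Leray–Hirsch theorem gives
$$X\text{ splits over }Y\times S\iff X\text{ splits over }S\text{ and }X_S\text{ splits over }Y.\tag{7}$$

Put $T_m=S_z\times(P_z)^m$. We claim that $X$ splits over $P_g\times T_m$ for $g=x,y$ and all $m\geq0$.

First let $m=0$. A $p$-group acts trivially on any free $\mathbb Z_{(p)}$-module of rank less than $p-1$. By the Wang sequence, $X$ therefore splits over $S_z$, and the mapping torus $X'=X_{S_z}$ has free $\mathbb Z_{(p)}$-cohomology of rank $2b$. So $G$ acts trivially on that cohomology too.

In the $\mathbb Z_{(p)}$ spectral sequence of $X'$ over $BG$, the differential $d_2$ of a fibre class lies in a sum of copies of
$$H^2(G;\mathbb Z_{(p)})=\operatorname{Hom}(G,\mathbb Q/\mathbb Z).$$
These classes restrict to zero on $\langle g\rangle$, since $g\in[G,G]$. As $P_g$ has dimension two, $X'$ splits over $P_g$. Now (7) proves the claim for $m=0$.

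Assume the claim for $m$. Multiplying the two circle factors shows that $P_g\times S_z\times T_m\to BG$ factors up to homotopy through $P_g\times T_m$. By (7), $X_{T_m}$ splits over $P_g\times S_z$ for $g=x,y$. By Lemma 5.1 it splits over $P_g\times P_z$. Applying (7) again proves the claim for $m+1$.

In particular $X$ splits over $(P_z)^m$, so $H^*((P_z)^m)\to H^*(X_{(P_z)^m})$ is injective. Take $m=\lfloor d/2\rfloor+1<p$, and let $t$ generate $H^2(Z)$. The class $t^m$ pulls back to $m!\,t_1\cdots t_m\ne0$ on $(P_z)^m$. But its pullback to $X_{(P_z)^m}$ factors through $H^{2m}(X/Z)=0$. This is a contradiction. ∎

## 6. The discrete degree of symmetry

Let $M$ be a compact connected topological $n$-manifold. For an effective action of a finite abelian $p$-group $G$, let $U$ be the set of interior points with trivial stabilizer. It is open, and it is dense by Newman's theorem. The following consequence of [CMPS] is also used in [CPS].

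**Lemma 6.1.** *The dimension of $H_*(U;\mathbb F_p)$ is bounded in terms of $M$ alone.*

*Proof.* First suppose that $M$ is orientable or $p=2$, and let $M^\circ$ be the interior. For abelian $p$-groups, [CMPS, Theorem 1.3] bounds the number of distinct stabilizers in terms of the manifold. So $M^\circ\setminus U$ is a union of boundedly many fixed sets of subgroups.

Every intersection $\Phi$ of these sets is again such a fixed set. The Smith–Floyd inequality [Bo, Chapter III] gives
$$\dim H_c^*(\Phi;\mathbb F_p)\le\dim H_c^*(M^\circ;\mathbb F_p).$$
Mayer–Vietoris and the exact sequence of a closed subset now bound $\dim H_c^*(U;\mathbb F_p)$. Poincaré duality gives the result.

In the remaining case, lift the action to the orientation cover. Since $|G|$ is odd, the free locus upstairs is a double cover of $U$. The result follows by transfer. ∎

The next argument is modelled on the patching of complexes by Calegari and Geraghty [CG]. A complex of free modules over a local ring is *minimal* if its differentials have entries in the maximal ideal $\mathfrak m$.

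**Lemma 6.2.** *Let $k_i$ be fields, let $q_i\to\infty$, and put*
$$R_i=k_i[x_1,\dots,x_r]/(x_1^{q_i},\dots,x_r^{q_i}).$$
*Let $F^i$ be minimal complexes of finite free $R_i$-modules in degrees $0,\dots,d$, with $H_0(F^i)\ne0$ and $\dim H_*(F^i)\le b$. Then $r\le d$.*

*If $r=d$ and $\dim H_0(F^i)=1$ for all $i$, then for infinitely many $i$ the complex $F^i/\mathfrak m^2F^i$ is isomorphic to the Koszul complex on $x_1,\dots,x_r$ modulo $\mathfrak m^2$.*

*Proof.* In the derived category, $F^i$ is an iterated extension of at most $b$ copies of $k_i$, placed in degrees $0,\dots,d$. This has two consequences.

First, since $\dim\operatorname{Tor}^{R_i}_a(k_i,k_i)=\binom{a+r-1}{a}$, minimality bounds the rank of each term of $F^i$ by $b\binom{d+r}{r}$. Passing to a subsequence, we may assume that the ranks are independent of $i$.

Second, $\mathfrak m^b$ kills the endomorphisms of $F^i$ in the derived category. Since $F^i$ is a bounded free complex, multiplication by each $x_j^b$ is null-homotopic.

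Let $k$ be a nonprincipal ultraproduct of the $k_i$. Taking coefficients one monomial at a time defines a ring homomorphism
$$\prod_iR_i\longrightarrow S=k[[x_1,\dots,x_r]].$$
Apply it to the matrices of the differentials and of the null-homotopies. We obtain a minimal complex $F$ of finite free $S$-modules in degrees $0,\dots,d$, on which each $x_j^b$ is null-homotopic. Its homology has finite length, and $H_0(F)\ne0$ by minimality.

Suppose $d\le r$. Since $S$ has depth $r$, the acyclicity lemma of Peskine and Szpiro [PS] gives $H_j(F)=0$ for $j>0$. So $F$ resolves a nonzero module of finite length. By the Auslander–Buchsbaum formula, such a module has projective dimension $r$. Hence $d=r$. This proves the first assertion.

Under the additional hypotheses, $F^i_0=R_i$ and each $x_j$ is a boundary. This passes to $F$. So $F$ is a minimal resolution of $k$, and is isomorphic to the Koszul complex. Modulo $\mathfrak m^2$, an isomorphism and its inverse are described by finitely many elements of $k$ satisfying finitely many polynomial equations. These equations hold in $k_i$ for infinitely many $i$. ∎

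*Proof of Theorem 6.* Suppose $(\mathbb Z/m)^r$ acts effectively on $M$ for arbitrarily large $m$. Passing to subgroups, we obtain effective actions of $G_i=(\mathbb Z/q_i)^r$, where $q_i\to\infty$ and $q_i$ is a power of a prime $p_i$. By Minkowski's bound we may also assume that $G_i$ acts trivially on $H^1(M;\mathbb Z)$.

*The inequality.* The group algebra $\mathbb F_{p_i}G_i$ is a ring $R_i$ as in Lemma 6.2. Let $U_i$ be the free locus. Its singular chain complex is free over $R_i$ and has finite-dimensional homology. It is therefore homotopy equivalent to a minimal complex $F^i$ of finite free modules, with
$$\operatorname{rank}F^i_j=\dim H_j(U_i/G_i;\mathbb F_{p_i}).$$
Since $U_i/G_i$ is an $n$-manifold, $F^i$ lies in degrees $0,\dots,n$. Lemmas 6.1 and 6.2 give $r\le n$.

*The case of equality.* Suppose $r=n$. If $U_i\ne M$, then $U_i$ has no compact component, and so $F^i_n=0$. By Lemma 6.2 this happens for only finitely many $i$. Thus $M$ is closed, and all but finitely many of the actions are free.

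Choose a large $i$ as in the second part of Lemma 6.2. Drop the index and put $Y=M/G$. Cup product with a class in $H^1(G;\mathbb F_p)=(\mathfrak m/\mathfrak m^2)^*$ is, up to sign, the connecting map for the corresponding extension of $\mathbb F_p$ by $\mathbb F_p$. It is therefore determined by the complex modulo $\mathfrak m^2$. For the Koszul complex it is exterior multiplication. Hence $H^*(Y;\mathbb F_p)$ is an exterior algebra on $n$ classes of degree one.

Now consider the exact sequence
$$H^1(M;\mathbb Z/q)^G\to H^2(G;\mathbb Z/q)\to H^2(Y;\mathbb Z/q).$$
The middle group has order $q^{n+\binom n2}$. The last group has order at most $q^{\binom n2}$, as one sees by filtering $\mathbb Z/q$ by copies of $\mathbb F_p$. So
$$q^n\le|H^1(M;\mathbb Z/q)|\le q^{b_1(M)}\,|\operatorname{Tors}H_1(M;\mathbb Z)|.$$
Since $q$ is large, $b_1(Y)=b_1(M)\ge n$. Consequently every class in $H^1(Y;\mathbb F_p)$ lifts to an integral class.

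It follows that reduction modulo $p$ is onto in every degree, so $H^*(Y;\mathbb Z)$ has no $p$-torsion. The product of integral lifts of a basis of $H^1(Y;\mathbb F_p)$ is nonzero modulo $p$, and hence has infinite order. Thus $M$ is orientable and admits a map of nonzero degree to $T^n$.

For a manifold with such a map, [M1, Theorem 1.3] states that $\operatorname{disc\text{-}sym}(M)=n$ implies that $H^*(M;\mathbb Z)\cong H^*(T^n;\mathbb Z)$ as rings and that the universal abelian cover is acyclic.

*Rigidity.* Put $\pi=\pi_1M$ and $K=[\pi,\pi]$, and let $\pi'\trianglelefteq\pi$ have finite index. The discrete degree of symmetry does not decrease under finite covers [M1, Theorem 1.12]. So the conclusions above also hold for the cover corresponding to $\pi'$.

Both $H_1(\pi')$ and its quotient $\pi'/(\pi'\cap K)$ are then isomorphic to $\mathbb Z^n$. Hence $[\pi',\pi']=\pi'\cap K$. The finite group $K/(\pi'\cap K)$ therefore acts freely on the acyclic manifold $\widetilde M/[\pi',\pi']$, and by Smith theory it is trivial.

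So $K$ lies in every normal subgroup of finite index. If $\pi$ is residually finite, then $K=1$ and $\widetilde M$ is contractible. Thus $M$ is homotopy equivalent to $T^n$. It is homeomorphic to $T^n$ by the topological rigidity of tori, due to Hsiang–Wall, Freedman and Perelman (see the references in [M1, §1]). ∎
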